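\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\op}{\operatorname}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ag}{{\rm A}_g}
\newcommand{\Mg}{\overline{\rm M}_g}
\newcommand{\sMg}{\overline{\mathcal M}_g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Brauer groups of coarse moduli spaces]{Brauer groups and second homotopy groups
of moduli of abelian varieties and stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ag$ be the coarse moduli space of complex principally polarized abelian varieties of
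dimension $g\geq 4$, and let $p$ be a prime. We prove that the $p$--rank of the Brauer group of
$\Ag$, which is also the $p$--rank of the torsion in $\pi_2(\Ag)$, equals
$\exp(c_p\,g^2\log g+O(g^2))$, where $c_2=1/2$ and $c_p=1/(p-1)$ for odd $p$. The moduli stack,
on the other hand, has trivial Brauer group. We also show that the stability theorems for the
rational cohomology of $\Ag$ and of its Satake compactification fail modulo every prime, in every
degree at least two. Finally, the coarse moduli space of stable curves of genus $g$ is shown to
have nonzero Brauer group for all $g\geq 3$, and the $p$--primary part of this group is computed
for all $p>g+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H_g$ be the Siegel upper half space, and let $\Gamma=\op{Sp}_{2g}(\ZZ)$. The quotient
$\Ag=\Gamma\backslash\mathbb H_g$ is the coarse moduli space of the stack $\mathcal A_g$ of
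principally polarized abelian varieties of dimension $g$. Since $\Gamma$ is generated by elements
of finite order, a theorem of Armstrong \cite{Ar} shows that $\Ag$ is simply connected. This paper
concerns the next homotopy group. Its torsion is dual to the Brauer group $\op{Br}(\Ag)$, the group
of classes of Azumaya algebras on the variety $\Ag$.

The corresponding questions for the stack have simple answers. For $g\geq 4$ we have
$H_2(\Gamma,\ZZ)=\ZZ$ (see \cite{KK}), and the Brauer group of $\mathcal A_g$ vanishes. Moreover,
the integral homology of $\Gamma$ in a fixed degree is independent of $g$ for large $g$ \cite{Ch}.
The rational cohomology of $\Ag$ stabilizes as well \cite{Bo}, and so does that of its Satake
compactification \cite{CL}. These results leave open the integral topology of the varieties
themselves, and we know of no earlier computation of $\pi_2(\Ag)$ or $\op{Br}(\Ag)$ for large $g$.

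For a prime $p$, set
$$
q=p\ \text{ if $p$ is odd},\qquad q=4\ \text{ if $p=2$}.
$$
Euler's function is denoted by $\varphi$. Our main result is the following (see Proposition
\ref{propA} and Section \ref{sec:proof}).

\begin{theorem}\label{thm1}
For $g\geq 4$ the group $\op{Br}(\Ag)$ is finite, and
$$
\pi_2(\Ag)\,\cong\,\ZZ\oplus\op{Hom}(\op{Br}(\Ag),\,\QQ/\ZZ).
$$
For every fixed prime $p$, as $g\to\infty$,
$$
\log\,\dim_{\FF_p}\op{Br}(\Ag)[p]\;=\;\frac{g^2\log g}{\varphi(q)}+O(g^2).
$$
\end{theorem}

The lower bound persists in all higher degrees and on all compactifications (see Section
\ref{sec:higher}).

\begin{theorem}\label{thm2}
Fix a prime $p$ and an integer $k\geq 2$. Let $g$ tend to infinity through the multiples of
$\varphi(q)/2$, and let $Y_g$ be any complex variety containing $\Ag$ as a Zariski open subset. Then
$$
\log\,\dim H^k(Y_g,\,\FF_p)\;\geq\;\frac{g^2\log g}{\varphi(q)}-O(g^2).
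$$
In particular, the mod $p$ cohomology of $\Ag$ does not stabilize in any degree $k\geq 2$. The same
holds for the Satake compactification and for any choice of toroidal compactifications.
\end{theorem}

The underlying reason is as follows. A line bundle on the stack gives a character of the
automorphism group of each object, and these characters vary continuously. The Brauer group of the
coarse space measures the continuous families of characters which do not come from a line bundle. A
definite unimodular hermitian lattice over $\ZZ[\zeta_q]$ gives an abelian variety with an
automorphism that does not deform. If the lattice has no further symmetry of $p$--power order, then
a character can be prescribed at this point independently of all other points. The mass formula shows
that there are very many such lattices. It also shows that they account for the correct order of
growth.

Several ideas used here are classical. That local class groups of singular points can produce Brauer
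classes goes back to Mumford and Grothendieck \cite{Gr}; see also \cite{Bri}. Isolated singular points
of $\Ag$ were studied in \cite{GMZ}. The use of the mass formula to show that most definite lattices
have no symmetry is due to Bannai \cite{Ba}; we prove the version that we need.

The same method applies to the coarse moduli space $\Mg$ of stable curves, where it gives exact
answers at large primes (see Section \ref{sec:curves}). For an integer $h\geq 0$, put $\eta=1$ if
$h\geq 2$ and $\eta=0$ otherwise, and define
\begin{equation}\label{ts}
t_1=\binom{h+2}{2}+3h+\eta,\quad t_2=\Big\lfloor\frac h2\Big\rfloor+1+h+\eta,\quad
t_3=\begin{cases}1+\eta&\text{if }3\mid h,\\ \eta&\text{if }3\nmid h.\end{cases}
\end{equation}

\begin{theorem}\label{thm3}
Let $g\geq 3$, and let $p>g+1$ be a prime. If $p>2g+1$, then $\op{Br}(\Mg)$ has no $p$--torsion.
Otherwise, put $h=g-(p-1)/2$. The $p$--primary part of $\op{Br}(\Mg)$ is then elementary abelian of rank
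$$
\frac{(p-2)t_1+3t_2-\varepsilon t_3}{6}-\rho .
$$
Here $\varepsilon=2$ if $p\equiv 1 \pmod 3$ and $\varepsilon=0$ otherwise, while $\rho=1$ if $h=0$ and
$\rho=h+2$ otherwise.
\end{theorem}

\begin{corollary}\label{cor1}
For every $g\geq 3$ the group $\op{Br}(\Mg)$ is nonzero, and $\pi_2(\Mg)$ is not torsion-free.
\end{corollary}

We do not determine the $p$--primary part of $\op{Br}(\Mg)$ for $p\leq g+1$.

\section{Brauer group of a coarse moduli space}

\subsection{Inertia characters}

Let $\mathcal Y$ be a connected smooth separated Deligne--Mumford stack of finite type over
$\mathbb C$, with quasiprojective coarse moduli space $c:\mathcal Y\longrightarrow Y$. The
automorphism group of a point $y$ will be denoted by $G_y$. Near $y$ the stack is analytically
isomorphic to $[B/G_y]$, where $B$ is a ball with a linear action of $G_y$.

\begin{definition}
An \emph{inertia character} of $\mathcal Y$ is a family of homomorphisms
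$\theta_y:G_y\longrightarrow\QQ/\ZZ$ with the following property. In each chart $[B/G_y]$, the
homomorphism attached to $b\in B$ is the restriction of $\theta_y$ to the stabilizer of $b$. The group
of inertia characters is denoted by $\op{C}(\mathcal Y)$.
\end{definition}

Equivalently, an inertia character is a locally constant function on the inertia stack which is
additive on each $G_y$. The inertia stack has finitely many components, so $\op{C}(\mathcal Y)$ is
finite. Identify $\QQ/\ZZ$ with the group of roots of unity. The action of the groups $G_y$ on the
fibers of a line bundle then defines a homomorphism
$\op{Pic}(\mathcal Y)\longrightarrow\op{C}(\mathcal Y)$.

\subsection{An exact sequence}

\begin{proposition}\label{prop:seq}
Assume that $H^2(\mathcal Y,\ZZ)$ is generated by Chern classes of line bundles. Then
$\op{Br}(Y)\cong H^3(Y,\ZZ)_{\rm tors}$, and there is an exact sequence
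$$
\op{Pic}(\mathcal Y)\longrightarrow\op{C}(\mathcal Y)\longrightarrow\op{Br}(Y)
\longrightarrow H^3(\mathcal Y,\ZZ)_{\rm tors}.
$$
If $Y$ is simply connected, then $\op{Br}(Y)$ is dual to the torsion subgroup of $\pi_2(Y)$.
\end{proposition}

\begin{proof}
The stalk of $R^jc_*\ZZ$ at $y$ is $H^j(G_y,\ZZ)$. Hence $R^0c_*\ZZ=\ZZ$ and $R^1c_*\ZZ=0$. Since
$H^2(G_y,\ZZ)=\op{Hom}(G_y,\QQ/\ZZ)$, we also have $H^0(Y,R^2c_*\ZZ)=\op{C}(\mathcal Y)$. The Leray
spectral sequence therefore gives an exact sequence
\begin{equation}\label{leray}
H^2(\mathcal Y,\ZZ)\longrightarrow\op{C}(\mathcal Y)\stackrel{d_3}{\longrightarrow}
H^3(Y,\ZZ)\longrightarrow H^3(\mathcal Y,\ZZ).
\end{equation}
Its first map takes the Chern class of a line bundle to the associated inertia character.

As $Y$ is quasiprojective, Gabber's theorem \cite{dJ} identifies $\op{Br}(Y)$ with the torsion of
$H^2_{\text{\'et}}(Y,\mathbb G_m)$. By the Kummer sequence, this is the cokernel of
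$\op{Pic}(Y)\otimes\QQ/\ZZ\longrightarrow H^2(Y,\QQ/\ZZ)$. Some power of each line bundle on
$\mathcal Y$ descends to $Y$, so $\op{Pic}(Y)$ spans $H^2(Y,\QQ)=H^2(\mathcal Y,\QQ)$. The image of
the above map is thus $H^2(Y,\ZZ)\otimes\QQ/\ZZ$, and its cokernel is $H^3(Y,\ZZ)_{\rm tors}$.

Since $\op{C}(\mathcal Y)$ is finite, the asserted sequence follows from \eqref{leray}. The last
statement follows from the Hurewicz and universal coefficient theorems.
\end{proof}

\subsection{The case of abelian varieties}

The fixed locus in $\mathbb H_g$ of a finite subgroup of $\Gamma$ is nonempty and connected. So
$\op{C}(\mathcal A_g)$ is the group of conjugation invariant $\QQ/\ZZ$--valued functions on the
elements of finite order of $\Gamma$ whose restriction to every finite subgroup is a homomorphism.
Let $\lambda\in\op{C}(\mathcal A_g)$ be the character of the Hodge line bundle.

\begin{proposition}\label{propA}
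For $g\geq 4$ we have $\op{Br}(\Ag)\cong\op{C}(\mathcal A_g)/\langle\lambda\rangle$, and $\pi_2(\Ag)$
is the direct sum of $\ZZ$ and the dual of this finite group.
\end{proposition}

\begin{proof}
For $g\geq 4$ it is known that $H_1(\Gamma,\ZZ)=0$ and $H_2(\Gamma,\ZZ)=\ZZ$, and that the Hodge class
generates $H^2(\Gamma,\ZZ)$; see \cite{KK}. In particular $H^3(\mathcal A_g,\ZZ)$ is torsion-free and
$H_2(\Ag,\ZZ)$ has rank one. Now apply Proposition \ref{prop:seq}.
\end{proof}

\section{Hermitian lattices}

In this section the prime $p$ is fixed, and all implied constants depend only on $p$.

\subsection{Notation}

Let $m\geq 3$ be a power of $p$, and let $\zeta$ be a primitive $m$-th root of unity. Put
$$
E=\QQ(\zeta),\quad F=\QQ(\zeta+\zeta^{-1}),\quad\mathcal O=\ZZ[\zeta],\quad e=[F:\QQ]=\varphi(m)/2 .
$$
The quadratic character of $E/F$ is denoted by $\chi$, and the discriminants by $d_E$ and $d_F$.
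Exactly one finite prime of $F$ ramifies in $E$, namely the unique prime over $p$; its residue field
is $\FF_p$. The different of $E/F$ is generated by $\zeta-\zeta^{-1}$, which divides $p$.

The different of $F$ is principal, so the different of $E$ has a generator $\delta$ with
$\overline\delta=-\delta$. When $m=q$ we take $\delta=q/(\zeta-\zeta^{-1})$. The formula
\begin{equation}\label{trace}
\omega(v,w)=\op{Tr}_{E/\QQ}\big(\langle v,w\rangle/\delta\big)
\end{equation}
gives a bijection between the hermitian forms $\langle\,,\rangle$ on an $E$--vector space and the
$\zeta$--invariant alternating $\QQ$--bilinear forms $\omega$ on it. An $\mathcal O$--lattice $L$ has
the same dual $L^\vee$ for both forms. It is \emph{integral} if $L\subset L^\vee$, and
\emph{unimodular} if $L=L^\vee$. The \emph{mass} of a set of isometry classes of definite lattices is
the sum of the numbers $1/|\op{Aut}(L)|$.

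\begin{lemma}\label{over}
If $L$ is integral and $L^\vee/L$ is a $p$--group, then $L$ is contained in a unimodular
$\mathcal O$--lattice.
\end{lemma}

\begin{proof}
If $L\neq L^\vee$, choose $v\in L^\vee\setminus L$ with $(1-\zeta)v\in L$. Then
$(1-\zeta)\langle v,v\rangle\in\mathcal O$. Nonzero elements of $F$ have even valuation at $1-\zeta$,
so $\langle v,v\rangle\in\mathcal O$. Hence $L+\mathcal Ov$ is integral, and we conclude by induction
on $[L^\vee:L]$.
\end{proof}

Call two $\ZZ$--lattices in a $\QQ$--vector space of dimension $d$ \emph{$s$--close} if they have a
common sublattice whose index in each divides $p^s$. Passing to one subgroup of index $1$ or $p$ at a
time, we see that a lattice has at most $p^{ds}$ sublattices of index dividing $p^s$. By duality the
same bound holds for overlattices. Consequently,
\begin{equation}\label{close}
\text{at most $p^{2ds}$ lattices are $s$--close to a given one.}
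\end{equation}

\subsection{An upper bound}

A lattice in a nondegenerate hermitian space $V$ of dimension $n$ is \emph{maximal} if it is maximal
among the $\mathcal O$--lattices on which $\langle v,v\rangle$ is integral. We use the following known
facts.
\begin{enumerate}
\item The maximal lattices in $V$ form one genus. If $V$ is indefinite at some real place of $F$, the
number of classes in this genus is at most $2^t h_E$. Here $h_E$ is the class number of $E$, and $t$
is the number of finite primes ramified in $E/F$, so $t=1$ in our case \cite[\S\S4--5]{Sh}.

\item If $V$ is definite, of either sign, at every real place, the mass of this genus is
$$
2^{1-ne}\prod_{j=1}^n|L(1-j,\chi^j)|\,\prod_v\lambda_v .
$$
Here $0<\lambda_v\leq(Nv)^n$ for each finite place $v$ of $F$, and $\lambda_v=1$ if $v$ is unramified
and $V_v$ contains a unimodular lattice \cite[\S\S2--4]{GHY}.
\end{enumerate}

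Let $u(m,n)$ be the number of isometry classes of unimodular hermitian $\mathcal O$--lattices of rank
$n$, with arbitrary signatures.

\begin{lemma}\label{upper}
With $d=\varphi(m)n$, we have
$$
\log u(m,n)\,\leq\,\frac{d^2\log d}{4\varphi(m)}+O(d^2),
$$
uniformly in $m$ and $n$.
\end{lemma}

\begin{proof}
Let $L$ be unimodular, and put $V=L\otimes\QQ$. The localizations of $V$ at the unramified finite
places are determined by $n$. By the Hasse principle there are at most $2(n+1)^e$ possibilities for $V$.

Choose a maximal lattice $M\supset L$. Polarization shows that
$(\zeta-\zeta^{-1})\langle M,M\rangle\subset\mathcal O$. Hence $pM\subset M^\vee\subset L\subset M$, and
there are at most $p^{d^2}$ choices of $L$ for each $M$. It remains to bound the number of classes of
maximal lattices in $V$. Note that $nm\leq 2d$.

In the indefinite case use (1). Every ideal class of $E$ contains an integral ideal of norm at most
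$|d_E|^{1/2}$, so $h_E\leq\zeta_E(2)|d_E|\leq(2m)^{2e}$. The logarithm of this number is $O(d^2)$.

In the definite case, reduction modulo $3$ is injective on $\op{Aut}(M)$. So the class number is at
most $3^{d^2}$ times the mass. The value $L(1-j,\chi^j)$ is a product of $e$ values $L(1-j,\psi)$, with
$\psi$ a primitive Dirichlet character of conductor dividing $m$. The formula
$L(1-j,\psi)=-B_{j,\psi}/j$ gives $|L(1-j,\psi)|\leq(jm)^j$. By (2), the mass is at most
$2p^n(2d)^{en(n+1)/2}$. Since $en^2/2=d^2/(4\varphi(m))$, the lemma follows.
\end{proof}

\subsection{Lattices without symmetry}

From now on $\mathcal O=\ZZ[\zeta]$ with $\zeta$ of order $q$, and $e=\varphi(q)/2$. Let $\mathcal L_n$
be the set of isometry classes of totally positive definite unimodular $\mathcal O$--lattices of rank
$n$. Its mass will be denoted by $\mu(n)$.

\begin{lemma}\label{ratio}
There is a constant $C$ such that $\mu(n)\geq C^{-n}(n!)^e\mu(n-1)$ for all $n\geq 2$. In particular,
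\begin{equation}\label{lower}
\log\mu(n)\,\geq\,\tfrac e2\,n^2\log n-O(n^2).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $n\geq 5$. Let $r(L)$ be the number of $w\in L$ with $\langle w,w\rangle=1$. Such a
vector gives a splitting $L=\mathcal Ow\oplus w^\perp$, so
$$
\mu(n-1)=\sum_{L\in\mathcal L_n}\frac{r(L)}{|\op{Aut}(L)|}.
$$
Siegel's formula for hermitian forms \cite{Bra}, \cite{We} says that the average of $r(L)$ over a
genus, with weights $1/|\op{Aut}(L)|$, equals
$$
|d_F|^{1/2}|d_E|^{-n/2}\left(\frac{(2\pi)^n}{(n-1)!}\right)^{e}\prod_v\alpha_v .
$$
Here $v$ runs over the finite places of $F$. The number $\alpha_v$ is the density at $1$ of the image of
the Haar probability measure of $L_v$ under $w\mapsto\langle w,w\rangle$.

For unramified $v$ we have $\alpha_v=1-\chi(v)^n(Nv)^{-n}$, and the product of these factors is at most
$\zeta_F(2)$. At the ramified place, the image measure is invariant under multiplication by norms of
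units. These norms form a subgroup of index two in the units of $F_v$, whose measure is at least
$1/4$. So $\alpha_v\leq 4$. Thus the average of $r(L)$ over each genus is at most $C^n/(n!)^e$, and we
sum over the genera.
\end{proof}

\begin{definition}
A lattice $L\in\mathcal L_n$ is \emph{$p$--rigid} if the group $\langle\zeta\rangle$ of scalars is a
Sylow $p$--subgroup of $\op{Aut}(L)$. The number of such lattices is denoted by $R(n)$.
\end{definition}

\begin{proposition}\label{rigid}
The $p$--rigid lattices have mass $(1-o(1))\mu(n)$. Consequently,
$\log R(n)\geq\frac e2n^2\log n-O(n^2)$ for large $n$.
\end{proposition}

\begin{proof}
Suppose that $L$ is not $p$--rigid. Then there is $x\in\op{Aut}(L)\setminus\langle\zeta\rangle$ with
$x^p\in\langle\zeta\rangle$. If $x^p$ generates $\langle\zeta\rangle$, we may replace $x$ by a power and
assume that $x^p=\zeta$. Otherwise we may multiply $x$ by a power of $\zeta$ and assume that $x^p=1$.

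First let $x^p=\zeta$. Then $x$ and $\omega$ make $L$ a unimodular hermitian lattice over
$\ZZ[\zeta_{pq}]$ of rank $n/p$, and this structure determines the original one. By Lemma \ref{upper}
the number of such $L$ is at most $\exp(\frac e{2p}n^2\log n+O(n^2))$. This is $o(\mu(n))$ by
\eqref{lower}.

Now let $x^p=1$. Then $x$ is diagonalizable over $E$, and it is not a scalar. Choose an eigenspace $V_1$
of dimension $k$ with $1\leq k\leq n/2$, and put
$$
L_1=L\cap V_1,\qquad L_2=L\cap V_1^\perp .
$$
The projector onto $V_1$ lies in $\frac1p\mathcal O[x]$, so $L/(L_1\oplus L_2)$ is killed by $p$. It is
a quotient of $L/L_2\cong\ZZ^{2ek}$, so its order divides $p^{2ek}$. By Lemma \ref{over} there are
unimodular lattices $L_i'\supset L_i$. As $L$ and $L_1'\oplus L_2'$ are both unimodular, $L_1\oplus L_2$
has the same index in each. Hence they are $2ek$--close.

Fix $L'_1$ and $L'_2$, and let $\Sigma$ be the set of unimodular lattices that are $2ek$--close to
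$L_1'\oplus L_2'$. By \eqref{close} we have $\log|\Sigma|=O(kn)$. The group
$G=\op{Aut}(L_1')\times\op{Aut}(L_2')$ acts on $\Sigma$, and the stabilizer of $L\in\Sigma$ embeds in
$\op{Aut}(L)$. So the isometry classes occurring in $\Sigma$ have mass at most $|\Sigma|/|G|$. Summing
over $L_1'$ and $L_2'$, the lattices arising for a given $k$ have mass at most
$$
\exp(O(kn))\,\mu(k)\,\mu(n-k).
$$
Lemmas \ref{upper} and \ref{ratio} give
$$
\log\mu(k)\leq\tfrac e2k^2\log n+O(kn),\qquad
\log\frac{\mu(n)}{\mu(n-k)}\geq ek(n-k)\log n-O(kn).
$$
Since $k\leq n/2$, the above mass is at most $\mu(n)\exp(-\frac e4kn\log n+O(kn))$. The sum of these
bounds over $k$ is $o(\mu(n))$, which proves the first assertion. The second follows from
\eqref{lower}, because the number of classes in a set is at least its mass.
\end{proof}

\section{Brauer group of the moduli space of abelian varieties}

\subsection{Characters attached to lattices}

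Write $g=en+g'$ with $0\leq g'<e$, and assume that $n\geq 1$. For $L\in\mathcal L_n$, equip
$L\oplus\ZZ^{2g'}$ with the sum of the form \eqref{trace} and the standard symplectic form. This is a
unimodular symplectic lattice of rank $2g$. So its automorphism $(\zeta,1)$ defines an element
$x_L\in\Gamma$ of order $q$, up to conjugacy.

\begin{lemma}\label{conj}
If $x_L^b$ is conjugate to $x_{L'}$ in $\Gamma$, then $b\equiv 1\pmod q$ and $L\cong L'$.
\end{lemma}

\begin{proof}
The space $L\otimes\mathbb R$ is an orthogonal sum of positive definite complex hermitian spaces. On
them $\zeta$ acts by $\exp(2\pi ia/q)$, where $0<a<q/2$ and $p\nmid a$. On the summand indexed by $a$, our
choice of $\delta$ gives
\begin{equation}\label{sign}
\omega(x_L^bv,v)=-\frac4q\,\sin\frac{2\pi a}q\,\sin\frac{2\pi ab}q\,\langle v,v\rangle .
\end{equation}
The same formula for $L'$ shows that the quadratic form $\omega(x_{L'}v,v)$ is negative semidefinite.
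Hence so is $\omega(x_L^bv,v)$.

Note that $b$ is prime to $p$. For $q=4$, formula \eqref{sign} now forces $b\equiv 1$. For odd $p$, it
shows that multiplication by $b$ permutes the residues $1,\dots,(p-1)/2$. Their sum $(p^2-1)/8$ is
nonzero modulo $p$, so again $b\equiv 1$. Finally, $L$ with its hermitian form is recovered from
$\omega$ and $x_L$, because $L$ is the orthogonal complement of the sublattice fixed by $x_L$.
\end{proof}

\begin{lemma}\label{max}
If $L$ is $p$--rigid, then $\langle x_L\rangle$ is a maximal finite $p$--subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
Otherwise some strictly larger finite $p$--group $P$ normalizes $\langle x_L\rangle$. By Lemma
\ref{conj} it centralizes $x_L$, so $P\subset\op{Aut}(L)\times\op{Sp}_{2g'}(\ZZ)$. The second factor has
no element of order $p$, since $2g'<p-1$. Thus $P\subset\op{Aut}(L)$, contradicting rigidity.
\end{proof}

\begin{proposition}\label{chars}
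For each $p$--rigid $L\in\mathcal L_n$ there is an element $\theta^L\in\op{C}(\mathcal A_g)[p]$ with
$\theta^L(x_L)=1/p$, and with $\theta^L(x_{L'})=0$ for all other $L'\in\mathcal L_n$. In particular,
$\dim\op{C}(\mathcal A_g)[p]\geq R(n)$.
\end{proposition}

\begin{proof}
We define a homomorphism $\theta_H$ on each finite subgroup $H\subset\Gamma$. If $H$ contains no
conjugate of $x_L$, put $\theta_H=0$.

Suppose that $H$ contains a conjugate $x$ of $x_L$. By Lemma \ref{max}, $\langle x\rangle$ is a Sylow
$p$--subgroup of $H$. By Lemma \ref{conj}, it is central in its normalizer. Burnside's transfer theorem
then provides a normal $p$--complement. So there is a unique homomorphism
$\theta_H:H\longrightarrow\frac1p\ZZ/\ZZ$ with $\theta_H(x)=1/p$. By Sylow's theorem and Lemma
\ref{conj}, any other conjugate of $x_L$ in $H$ is conjugate to $x$ within $H$. Hence $\theta_H$ does not
depend on $x$.

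These homomorphisms are clearly compatible with conjugation. They are also compatible with an inclusion
$H'\subset H$. This is evident if $H'$ contains a conjugate of $x_L$, or if $H$ contains none. In the
remaining case, a Sylow $p$--subgroup of $H'$ is conjugate in $H$ to a subgroup of $\langle x^p\rangle$,
so $\theta_H$ vanishes on $H'$.

Thus the $\theta_H$ define an inertia character $\theta^L$. Its values on the elements $x_{L'}$ are as
stated, by Lemma \ref{conj}.
\end{proof}

\subsection{Conjugacy classes}

Let $N_p(g)$ denote the number of conjugacy classes of elements of $p$--power order in $\Gamma$.

\begin{proposition}\label{classes}
We have $\log N_p(g)\leq g^2\log g/\varphi(q)+O(g^2)$.
\end{proposition}

\begin{proof}
Let $x$ be an automorphism of $p$--power order of the symplectic lattice $\Lambda=\ZZ^{2g}$. Denoting
the cyclotomic polynomials by $\Phi_m$, put
$$
\Lambda_j=\ker\Phi_{p^j}(x),\qquad\Lambda_{\leq j}=\ker(x^{p^j}-1),\qquad
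d_j=\op{rank}_\ZZ\Lambda_j .
$$
The $\Lambda_j$ are mutually orthogonal, and $\sum_jd_j=2g$.

For $j\geq 1$, the ideal $(t^{p^{j-1}}-1,\,\Phi_{p^j}(t))$ of $\ZZ[t]$ contains $p$. So
$\Lambda_{\leq j}/(\Lambda_{\leq j-1}\oplus\Lambda_j)$ is killed by $p$. It is generated by $d_j$
elements. Therefore the index of $\bigoplus_j\Lambda_j$ in $\Lambda$ divides $p^{2g}$.

Each $\Lambda_j$ is contained in an $x$--stable unimodular lattice $\Lambda_j'$. For $p^j\geq 3$ this is
Lemma \ref{over}. For $p^j\leq 2$ it follows from the normal form of alternating forms, which also shows
that $\Lambda_j'$ is determined by $d_j$ up to isomorphism. The lattices $\Lambda$ and
$\bigoplus_j\Lambda_j'$ are $2g$--close. By \eqref{close},
$$
N_p(g)\,\leq\,p^{8g^2}\sum_{(d_j)}\ \prod_{p^j\geq 3,\ d_j>0}u\big(p^j,\,d_j/\varphi(p^j)\big).
$$
Only $O(\log g)$ indices $j$ can have $d_j>0$, so the sum has $\exp(O(\log^2g))$ terms. When $p^j\geq 3$
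we have $\varphi(p^j)\geq\varphi(q)$. Also $\sum_jd_j^2\leq 4g^2$. The bound now follows from Lemma
\ref{upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec:proof}

The first statement is Proposition \ref{propA}. An element of $\op{C}(\mathcal A_g)[p]$ is determined by
its values on the elements of $p$--power order. Dividing a finite abelian group by a cyclic subgroup
lowers its $p$--rank by at most one. Hence Propositions \ref{propA} and \ref{chars} give
$$
R(\lfloor g/e\rfloor)-1\,\leq\,\dim\op{Br}(\Ag)[p]\,\leq\,N_p(g).
$$
Since $\frac e2(g/e)^2=g^2/\varphi(q)$, the theorem follows from Propositions \ref{rigid} and
\ref{classes}. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec:higher}

Here $g=en$. Put $\overline\Gamma=\Gamma/\{\pm1\}$, and consider
$c:[\mathbb H_g/\overline\Gamma]\longrightarrow\Ag$. Let $\mathcal Q$ be the cone of
$\FF_p\longrightarrow Rc_*\FF_p$. The stalk of $\mathcal Q$ at $y$ computes the cohomology
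$H^j(G_y,\FF_p)$ in the degrees $j>0$. So $\mathcal Q$ is supported on the closed set $S$ of points $y$
with $p\mid|G_y|$.

Let $L\in\mathcal L_n$ be $p$--rigid. By \eqref{sign}, the centralizer of $x_L$ in
$\op{Sp}_{2g}(\mathbb R)$ preserves a definite quadratic form, so it is compact. The fixed locus of $x_L$
in $\mathbb H_g$ is the symmetric space of this centralizer, and hence it is a single point. Let $y_L$ be
its image in $\Ag$.

By Lemma \ref{max}, the image of $x_L$ generates a Sylow $p$--subgroup of $G_{y_L}$. This subgroup has
order $p$. There are three consequences.
\begin{itemize}
\item The points $y_L$ are distinct, by Lemma \ref{conj}.

\item Each $y_L$ is isolated in $S$, because every element of order $p$ in $G_{y_L}$ has only one fixed
point.

\item We have $H^{k-1}(G_{y_L},\FF_p)\neq 0$, because $\theta^L$ retracts $G_{y_L}$ onto its Sylow
subgroup.
\end{itemize}
So $\mathcal Q$ has a direct summand supported on the finite set $Z=\{y_L\}$. This summand contributes
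a subspace $W\subset H^{k-1}(\Ag,\mathcal Q)$ of dimension at least $R(n)$. Consider the exact sequence
$$
H^{k-1}(\overline\Gamma,\FF_p)\longrightarrow H^{k-1}(\Ag,\mathcal Q)
\stackrel{\partial}{\longrightarrow}H^k(\Ag,\FF_p).
$$
The dimension of its first term is bounded independently of $g$. For $\Gamma$ in place of
$\overline\Gamma$ this follows from homological stability \cite{Ch}, and one passes to $\overline\Gamma$
by the fibration $B\Gamma\to B\overline\Gamma\to K(\ZZ/2,2)$. Thus $\dim\partial(W)\geq R(n)-O(1)$.

The restriction of $\partial$ to $W$ factors through the cohomology with supports
$H^k_Z(\Ag,\FF_p)=H^k_Z(Y_g,\FF_p)$. It therefore factors through $H^k(Y_g,\FF_p)$. Proposition
\ref{rigid} now completes the proof. \qed

\section{Brauer group of the moduli space of stable curves}\label{sec:curves}

Throughout this section $g\geq 3$, and $p>g+1$ is a prime; thus $p\geq 5$.

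\subsection{The moduli stack}

The group $\op{Pic}(\sMg)=H^2(\sMg,\ZZ)$ is freely generated by the Hodge class $\lambda$ and the boundary
classes $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ \cite{AC1}, \cite{AC2}.

The torsion of $H^3(\sMg,\ZZ)$ is the cohomological Brauer group of $\sMg$. Since the stack is regular,
this group injects into that of the dense open substack $\mathcal M_g$ \cite[Proposition 2.5]{AM}. The
latter has no odd torsion: the second homology of the mapping class group is $\ZZ$ up to $2$--torsion
\cite{KS}, and its rational dual is spanned by $\lambda$. So Proposition \ref{prop:seq} gives
\begin{equation}\label{brm}
\op{Br}(\Mg)_{(p)}\,\cong\,\op{coker}\big(\op{Pic}(\sMg)\longrightarrow\op{C}(\sMg)_{(p)}\big),
\end{equation}
where the subscript indicates the $p$--primary part.

\subsection{Automorphisms of large prime order}

The components of the loci of curves with an automorphism of prime order are described in general in
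\cite{Co} and \cite{Ca}. In our range a direct argument is short.

\begin{lemma}\label{curve}
Let $X$ be a stable curve of genus $g$ with an automorphism $\sigma$ of order $p$. Then $p\leq 2g+1$,
and $\sigma$ acts trivially on all but one component of the normalization. That component $D$ has genus
$(p-1)/2$, and it is a cyclic cover of $\mathbb P^1$ branched at three points. All points of $D$ lying
over nodes are among the three fixed points. Moreover, $p^2$ does not divide $|\op{Aut}(X)|$.
\end{lemma}

\begin{proof}
Attach to each vertex of the dual graph as many loops as its genus. The resulting graph has first Betti
number $g$ and no vertex of valency less than three. Its automorphism group therefore acts faithfully on
its first homology $\ZZ^g$. Since $g<p-1$, this group has no element of order $p$. So every
$p$--subgroup of $\op{Aut}(X)$ fixes all components and all branches at the nodes.

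Let $D$ be a component of the normalization on which $\sigma$ acts nontrivially, with $s$ fixed points.
We have
$$
2g(D)-2=p\,\big(2g(D/\sigma)-2\big)+s(p-1),\qquad g(D)\leq p-2,\qquad s\neq 1 .
$$
The solutions $(g(D),\,g(D/\sigma),\,s)$ are $(0,0,2)$, $(1,1,0)$ and $((p-1)/2,0,3)$. Stability excludes
the first two. Since $g<p-1$, there is at most one component of genus $(p-1)/2$. Consequently a Sylow
$p$--subgroup of $\op{Aut}(X)$ embeds in $\op{Aut}(D)\subset\op{GL}_{p-1}(\ZZ)$. By Minkowski's bound
it has order $p$.
\end{proof}

For $p>2g+1$, this lemma and \eqref{brm} prove Theorem \ref{thm3}. Assume now that
$h=g-(p-1)/2\geq 0$.

Given $(X,\sigma)$, number the three fixed points on $D$. Let $\sigma$ act on the tangent line at the
$i$-th point by $\exp(2\pi\sqrt{-1}\,r_i/p)$. Then $r=(r_1,r_2,r_3)$ lies in
$$
\mathcal R=\{r\in(\FF_p^\times)^3\ \mid\ r_1^{-1}+r_2^{-1}+r_3^{-1}=0\}.
$$
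Every $r\in\mathcal R$ occurs, and it determines $D$ together with $\sigma$ and the numbering.

A \emph{type} is a partition of $\{1,2,3\}$ into blocks $B$, together with integers $g_B\geq 0$ such that
$$
\sum_B(g_B+|B|-1)=h .
$$
The curve $X$ has a type, which records that a connected curve of arithmetic genus $g_B$ is attached to
$D$ along the points of $B$. Here a singleton with $g_B=0$ means that nothing is attached, and a pair
with $g_B=0$ means that the two points are glued to each other.

Let $\mathcal T$ be the set of types. Count separately the partitions with three, two and one blocks. One
finds that $|\mathcal T|=t_1$, that a transposition fixes $t_2$ types, and that a $3$--cycle fixes $t_3$
types, with the $t_i$ as in \eqref{ts}.

\begin{proposition}\label{propC}
The group $\op{C}(\sMg)_{(p)}$ is the space of $S_3$--invariant functions
$\theta:\mathcal R\times\mathcal T\longrightarrow\FF_p$ such that $\theta(br,\tau)=b\,\theta(r,\tau)$ for
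all $b\in\FF_p^\times$. Its dimension is
$$
N=\big((p-2)t_1+3t_2-\varepsilon t_3\big)/6 .
$$
\end{proposition}

\begin{proof}
The pairs $(X,\sigma)$ with given $(r,\tau)$ are parametrized by a product of spaces
$\overline{\mathcal M}_{g_B,|B|}$, the unstable factors being omitted. This product is connected. At a
node lying on the image of $D$, the weight of $\sigma$ on the smoothing direction is $r_i$ or $r_i+r_j$.
Both are nonzero, so no such node can be smoothed equivariantly. Hence the connected components of the
stack of pairs $(X,\sigma)$ correspond to the $S_3$--orbits in $\mathcal R\times\mathcal T$.

By Lemma \ref{curve}, an element of $\op{C}(\sMg)_{(p)}$ is killed by $p$, and it is determined by its
values on these pairs. These values form a function $\theta$ as in the statement.

Conversely, take such a function. If $\theta(X,\sigma)\neq 0$, then $\sigma$ is not conjugate to any
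other power of itself. So Burnside's transfer theorem extends $\theta$ uniquely to a homomorphism
$\op{Aut}(X)\longrightarrow\FF_p$. On all the remaining groups $\op{Aut}(X)$ we take the zero
homomorphism. A homomorphism from one of these groups to $\FF_p$ is determined by its values on elements
of order $p$. So these homomorphisms are compatible in charts.

The dimension is the number of $S_3$--orbits in $(\mathcal R/\FF_p^\times)\times\mathcal T$ whose
stabilizer fixes the vector $r$ itself. The set $\mathcal R/\FF_p^\times$ has $p-2$ elements. A
transposition fixes exactly one of them, and it fixes the corresponding vectors. A $3$--cycle fixes
$\varepsilon$ of them, multiplying the vectors by a primitive cube root of unity; none of these is fixed
by a transposition. So we must discard $\varepsilon t_3$ pairs, and the orbit counting formula applied
to the rest gives $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

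In view of \eqref{brm} and Proposition \ref{propC}, it suffices to show that the image of
$\op{Pic}(\sMg)$ has dimension $\rho$.

The fiber of $\mathcal O(\delta_j)$ at $X$ is the determinant of the sum of the smoothing directions of
the nodes of type $j$. So for $j\geq 1$ the character of $\delta_j$ is the sum of the $r_i$ over the
singleton blocks $\{i\}$ of genus $j$. It vanishes for $j>h$; note that $h<g/2$. The character of
$\delta_0$ is the sum of the $r_i$ over all $i$ lying in blocks with at least two elements.

The character of $\lambda$ is the weight $\ell(r)$ of $\sigma$ on $\det H^0(D,\Omega^1_D)$, which does not
depend on the type. It is not identically zero. Indeed, for the curve $y^2=x^p-1$ it equals
$\pm\sum_{i=1}^{(p-1)/2}i=\pm(p^2-1)/8$. This settles the case $h=0$.

Let $h\geq 1$, and suppose that $c\lambda+\sum_{j=0}^hc_j\delta_j$ has zero character, with coefficients
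in $\FF_p$. Evaluate on the three types consisting of singletons of genera $h,0,0$ in some order. This
gives $c\,\ell(r)+c_hr_i=0$ for $i=1,2,3$. The $r_i$ are never all equal, so $c_h=0$, and then $c=0$.

Now take $r=(1,1,-1/2)$. For $0<j<h$, the singleton types with genera $(j,h-j,0)$ and $(j,0,h-j)$ give
$$
c_j+c_{h-j}=0,\qquad c_j-\tfrac12c_{h-j}=0 .
$$
So $c_j=0$. Finally, the type with the block $\{1,2\}$ of genus $h-1$ gives $2c_0=0$. Hence the image has
dimension $h+2$. \qed

\subsection{Proof of Corollary \ref{cor1}}

By Bertrand's postulate there is a prime $p$ with $g+1<p\leq 2g+1$; for $g=3$ we take $p=5$. If $h=0$,
then $p\geq 11$ and $N=(p+1-\varepsilon)/6\geq 2>\rho$. If $h\geq 1$, then $3t_2>\varepsilon t_3$, and so
$N>t_1/2\geq h+2=\rho$. In both cases $\op{Br}(\Mg)\neq 0$.

The variety $\Mg$ is simply connected, because it is normal and its open subset ${\rm M}_g$ is simply
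connected \cite{Ma}. The statement about $\pi_2(\Mg)$ now follows from Proposition \ref{prop:seq}. \qed

\begin{remark}
For example, the $5$--primary part of $\op{Br}(\overline{\rm M}_3)$ is $\ZZ/5\ZZ$. The $7$--primary parts
of $\op{Br}(\overline{\rm M}_4)$ and $\op{Br}(\overline{\rm M}_5)$ are $(\ZZ/7\ZZ)^3$ and $(\ZZ/7\ZZ)^9$
respectively.
\end{remark}

\end{document}
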